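# A short, unconditional proof of the Taylor–Tiep character bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taylor and Tiep proved an exponential bound for character values of a finite reductive group in good characteristic, at elements whose connected centraliser lies in a rational Levi subgroup. They assumed two hypotheses on character sheaves. We give a short proof that needs neither hypothesis and also treats elements whose centraliser lies in no proper Levi subgroup.

## 1. Introduction

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$ of semisimple rank $r$, with $p$ good for $G$. Let $F$ be the Frobenius endomorphism of an $\mathbb F_q$-structure on $G$. For an $F$-stable connected reductive subgroup $H\le G$, put
$$\alpha(H)=\max\Big\{\frac{\dim v^H}{\dim v^G}\;:\;1\ne v\in H^F\text{ unipotent}\Big\},$$
with $\alpha(H)=0$ if $H$ is a torus. Clearly $\alpha(H)\le\alpha(H')$ when $H\le H'$. For a Levi subgroup $M$, this is the constant $\alpha_G(M,F)$ of [TT].

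### Previous results

Bezrukavnikov, Liebeck, Shalev and Tiep [BLST] proved that $|\chi(g)|\le f(r)\chi(1)^{\alpha(M)}$ for $\chi\in\operatorname{Irr}(G^F)$ when the centraliser of $g$ lies in a *split* Levi subgroup $M$.

The main theorem of Taylor and Tiep [TT] extends this to every $F$-stable Levi subgroup, under two hypotheses:

- $(\mathcal R)$: Deligne–Lusztig induction agrees with induction of cuspidal character sheaves. This is known for large $q$ [L90].
- $(\mathcal W)$: a weak form of Lusztig's conjecture on characters and character sheaves holds for $F$ and for a suitable power of $F$.

As explained in [TT], both hold if $Z(G)$ is connected, and for $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$ when $q$ is large. I know of no other proof of the non-split case.

### What is new

**Theorem 1.** *There is a function $f:\mathbb N\to\mathbb N$ such that, for all $(G,F)$ as above, all $\chi\in\operatorname{Irr}(G^F)$ and all $g\in G^F$ with semisimple part $s$,*
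$$|\chi(g)|\le f(r)\,\chi(1)^{\alpha(C_G^\circ(s))}.$$

**Corollary 2.** *If $M$ is an $F$-stable Levi subgroup of $G$ and $g\in M^F$ satisfies $C_G^\circ(g)\le M$, then $|\chi(g)|\le f(r)\chi(1)^{\alpha(M)}$ for all $\chi\in\operatorname{Irr}(G^F)$.*

Corollary 2 is the main theorem of [TT] with both hypotheses removed. Theorem 1 also covers isolated $s$. Our $f$ is not explicit, because it depends on the lower bound for $q$ in [L90].

### Method and credit

The proof in [TT] bounds the degree of every constituent of ${}^*R_M^G\chi$. We avoid that problem. Instead we write $u\mapsto\chi(su)$ as the Fourier transform of a function $\mu_s$ on the nilpotent cone of $C_G^\circ(s)$, and prove two things.

1. The $\ell^2$-norm of $\mu_s$ is bounded. This follows from $\langle\chi,\chi\rangle=1$ by translating $s$ along tori.
2. A leading value of $\mu_s$ is, up to a power of $q$, the trace of $s$ on a generalised Whittaker space of $\chi$. That space is therefore nonzero, which forces $\chi(1)$ to be large.

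We do not use Lusztig's classification of characters, families, the theorems on unipotent supports and wave front sets, the split case, or any result of [TT]. Beyond basic Deligne–Lusztig theory, the one deep input is fact (D) below on generalised Green functions. It makes no reference to irreducible characters, and it already underlies [TT] through [T].

The method is modelled on the $p$-adic local character expansion of Howe and Harish-Chandra, and on its relation to Whittaker models found by Mœglin and Waldspurger [MW]. The Whittaker spaces are Kawanaka's [K]. Lemma 5 is a standard transversal slice argument; compare [L92, §2]. Lemma 7 is related to the formula for Kawanaka characters on mixed classes in [BDT, §7].

## 2. Reductions and quoted results

We write $a\ll b$ if $a\le cb$ with $c$ depending only on $r$, and $a\asymp b$ if $a\ll b\ll a$. The words "bounded" and "large" also refer to constants depending only on $r$. Let $w$ be the order of the Weyl group of $G$. Class functions are complex valued and carry the usual normalised inner product.

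### Large $q$

A connected linear algebraic group of dimension $d$ over $\mathbb F_q$ has between $(q-1)^d$ and $(q+1)^d$ rational points. Apply this modulo $Z^\circ(G)$. For closed $F$-stable subgroups $Z^\circ(G)\le B\le A\le G$ with boundedly many components, we get
$$|A^F|/|B^F|\asymp q^{\dim A-\dim B}.\tag{1}$$

Since $|\chi(g)|\le\chi(1)\le|G^F:Z^\circ(G)^F|^{1/2}$, Theorem 1 is trivial for bounded $q$. **From now on $q$ is large.**

### Choice of $G$

We first arrange that the Lie algebra is well behaved, even in type $A$.

Let $G_1=G_{\rm sc}\times Z^\circ(G)$, where $G_{\rm sc}$ is the simply connected cover of $[G,G]$. Let $N$ be the reduced kernel of $G_1\to G$, a finite central $p'$-group. Form $G_2\ge G_1$ by replacing each factor $\mathrm{SL}_n$, where $n=p^am$ and $p\nmid m$, by
$$\{(A,b)\in\mathrm{GL}_n\times\mathbb G_m:\det A=b^m\}.$$
This group is an étale cover of $\mathrm{GL}_n$. It is also the bijective image of $\mathrm{SL}_n\times\mathbb G_m$ under $(A,z)\mapsto(zA,z^{p^a})$. The Frobenius extends to $G_2$, with graph automorphisms inverting $b$ and $z$.

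Thus, for a torus $S$, there are bijective $F$-equivariant homomorphisms
$$G\times S\longleftarrow (G_1/N)\times S\longrightarrow G_2/N.$$
They preserve the finite groups, connected centralisers and dimensions of classes. We may therefore replace $(G,\chi,g)$ by $(G_2/N,\chi\otimes1,(g,1))$.

Up to isogenies of degree prime to $p$, the group $G$ is now a product of a torus, general linear groups, and simple groups in very good characteristic. Consequently:

- $\mathfrak g=\operatorname{Lie}G$ has a nondegenerate invariant symmetric form $(\,,)$ defined over $\mathbb F_q$.
- $p$ is *pretty good* [H]: the character lattice modulo the span of any set of roots has no $p$-torsion, and likewise for coroots.

Moreover, $p$ is very good for every Levi subgroup with a cuspidal unipotent pair, since type $A_{n-1}$ has such a pair only if $p\nmid n$ [L84, §10]. These three conditions say that $p$ is *acceptable* for $G$ [T, Definition 6.1].

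For semisimple $t\in G^F$, put $H_t=C_G^\circ(t)$. Its Lie algebra is the fixed space of $t$ in $\mathfrak g$, on which the form is nondegenerate. Its roots form a subset of those of $G$. Hence $p$ is acceptable for $H_t$ too.

### Quoted results

**(A) Lusztig restriction.** For semisimple $t\in G^F$, define a class function $\chi_t$ on $H_t^F$ by $\chi_t(u)=\chi(tu)$ for unipotent $u$, and $\chi_t=0$ elsewhere. Let $K$ be an $F$-stable Levi subgroup of $G$. If $t\in K^F$, the character formula [DM, 12.2] gives
$$({}^*R_K^G\chi)(tu)=\big({}^*R_{C_K^\circ(t)}^{H_t}\chi_t\big)(u)\qquad(u\in C_K^\circ(t)^F\text{ unipotent}).\tag{2}$$
The choice of parabolic subgroups is immaterial, as $q>2$ [BM].

The constituents of ${}^*R_K^G\chi$ have at most $w$ different central characters on $Z^\circ(K)^F$. Indeed, Lusztig restriction respects geometric Lusztig series, and a series determines this central character [B, §11]. A semisimple class of the dual group $G^*$ meets $K^*$ in at most $w$ classes.

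**(B) The logarithm** [T, §4]. A cocharacter $\lambda$ of $G$ defined over $\mathbb F_q$ gives a grading $\mathfrak g=\bigoplus\mathfrak g_i$. For $i\ge1$, let $U_i$ be the group generated by the root subgroups of $\lambda$-weight at least $i$.

There is a $G$-equivariant isomorphism $\log$ from the unipotent variety to the nilpotent cone, defined over $\mathbb F_q$, with the following properties. For every such $\lambda$ and $i=1,2$, we have $\log U_i=\mathfrak g_{\ge i}$ and
$$\begin{aligned}\log(uv)&\equiv\log u+\log v \pmod{\mathfrak g_{\ge i+1}}&&(u,v\in U_i),\\ \log[u,v]&\equiv c\,[\log u,\log v]\pmod{\mathfrak g_{\ge3}}&&(u,v\in U_1),\end{aligned}$$
where $c$ is a nonzero constant.

In (C) and (D), let $H=H_t$ and $\mathfrak h=\operatorname{Lie}H$. Taking $t$-fixed points shows that $\log$ identifies the unipotent variety of $H$ with the nilpotent cone of $\mathfrak h$.

**(C) Nilpotent orbits** [J, §§2, 5], [T, §3]. There are boundedly many nilpotent $H^F$-orbits in $\mathfrak h^F$. Let $y\in\mathfrak h^F$ be nilpotent. Then $C_H(y)$ has boundedly many components, so by (1) the $H^F$-orbit of $y$ has size $\asymp q^{\dim y^H}$. The orbit $y^H$ is stable under nonzero scalars and has tangent space $[\mathfrak h,y]$ at $y$.

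There is a cocharacter $\lambda$ of $H$, defined over $\mathbb F_q$, such that
$$y\in\mathfrak g_{-2},\qquad \ker(\operatorname{ad}y)\subseteq\mathfrak g_{\le0},\qquad C_G(y)\cap U_1=1.$$
We call such a $\lambda$ *adapted to $y$*. One takes the inverse of a cocharacter associated to $y$ in $H$. This can be chosen over $\mathbb F_q$ [M, Theorem 26], and it is also associated to $y$ in $G$ [FR].

**(D) Generalised Green functions.** Use $\log$ to identify unipotently supported class functions on $H^F$ with $H^F$-invariant functions on $\mathfrak h^F$ supported on nilpotent elements. Fix a nontrivial additive character $\psi$ of $\mathbb F_q$, and put
$$\widehat\mu(x)=\sum_{y\in\mathfrak h^F}\mu(y)\,\psi\big((x,y)\big).$$

For acceptable $p$ and large $q$, this space of class functions has an orthonormal basis $(Q_j)$ with the following properties. For each $j$ there are an $F$-stable Levi subgroup $L_j\le H$, with connected centre $Z_j$, and a unipotently supported class function $k_j$ on $L_j^F$, such that
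$$Q_j=R_{L_j}^Hk_j,\qquad \|k_j\|\le1,\tag{3}$$
and, for nilpotent $x$,
$$\widehat{Q_j}(x)=\zeta_j\,q^{(\dim H-\dim Z_j)/2}\,Q_j(x),\qquad\text{where }|\zeta_j|=1.\tag{4}$$

Here the $Q_j$ are Lusztig's generalised Green functions, scaled to norm one, and the $k_j$ are multiples of characteristic functions of cuspidal local systems. The basis property and (3) are due to Lusztig and rest on [L90]. They are stated in [DLM, §3], where $\|Q_j\|^2/\|k_j\|^2$ is the order of a centraliser in a relative Weyl group.

Formula (4) is due to Lusztig [L92] for large $p$ and to Letellier [Le, §6.2] for acceptable $p$; see also [T, §§6–11]. In Letellier's formulation, the unitary Fourier transform commutes with $R_{L_j}^H$ on $k_j$ up to sign. It sends $k_j$ to a root of unity times $q^{-\dim Z_j/2}$ times the extension of $k_j$ that is constant along $\operatorname{Lie}Z_j$. Restricting to nilpotent elements gives (4).

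## 3. A local expansion with bounded coefficients

Fix $\chi\in\operatorname{Irr}(G^F)$. In this section and the next, $t\in G^F$ is semisimple, $H=H_t$ and $\mathfrak h=\operatorname{Lie}H$.

**Lemma 3.** *Let $L$ be an $F$-stable Levi subgroup of $H$, and let $Z=Z^\circ(L)$. Then*
$$\frac1{|L^F|}\sum_{u\in L^F\ \mathrm{unipotent}}\big|({}^*R_L^H\chi_t)(u)\big|^2\le\frac{2w^3}{|Z^F|}.$$

*Proof.* Put $K=C_G(Z)$, an $F$-stable Levi subgroup of $G$, and let $\varphi={}^*R_K^G\chi$. Since $C_K^\circ(t)=C_H(Z)=L$, formula (2) gives
$$({}^*R_L^H\chi_t)(u)=\varphi(tu).$$

Choose an $F$-stable maximal torus $T$ of $L$. It contains $Z$ and $t$. Call $z\in Z^F$ *generic* if $\gamma(zt)\neq1$ for every root $\gamma$ of $(G,T)$ that is nontrivial on $Z$. For generic $z$ we have $C_G^\circ(zt)=C_K^\circ(zt)=L$. So (2) gives
$$\varphi(ztu)=\chi(ztu)\qquad(z\text{ generic},\ u\in L^F\text{ unipotent}).$$

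Most $z$ are generic. Indeed, if $\gamma$ is nontrivial on $Z$, the solutions of $\gamma(zt)=1$ form at most one coset of $Z^F\cap\ker\gamma=B^F$. Here $B<Z$ is the common kernel on $Z$ of the $F$-orbit of $\gamma$. The group $B$ has boundedly many components, because $G/Z^\circ(G)$ has boundedly many possible root data and sets of roots. By (1), the proportion of non-generic elements is $\ll q^{-1}$. As $q$ is large, it is at most $1/(2w)$.

Fix $u$, and put $b(z)=\varphi(ztu)$ and $E=\sum_{z\in Z^F}|b(z)|^2$. By (A), $b$ is a linear combination of at most $w$ characters of $Z^F$. Cauchy–Schwarz and Parseval give $|b(z)|^2\le wE/|Z^F|$ for every $z$. Hence the non-generic elements contribute at most $E/2$ to $E$, and
$$|\varphi(tu)|^2=|b(1)|^2\le\frac{2w}{|Z^F|}\sum_{z\text{ generic}}|\chi(ztu)|^2.\tag{5}$$

For generic $z$, the elements whose semisimple part is $G^F$-conjugate to $zt$ contribute
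$$|C_G(zt)^F|^{-1}\sum_u|\chi(ztu)|^2$$
to $\langle\chi,\chi\rangle=1$. We have $|C_G(zt)^F|\le w|L^F|$, and a conjugacy class meets $T$ in at most $w$ points. Therefore
$$\sum_{z\text{ generic}}\sum_u|\chi(ztu)|^2\le w^2|L^F|.$$
Summing (5) over $u$ proves the lemma. ∎

**Proposition 4.** *There is an $H^F$-invariant function $\mu_t$ on $\mathfrak h^F$, supported on nilpotent elements, such that*
$$\chi(tu)=\widehat{\mu_t}(\log u)\quad\text{for all unipotent }u\in H^F,\qquad\text{and}\qquad\sum_y|\mu_t(y)|^2\ll1.$$

*Proof.* Write $\chi_t=\sum_j a_jQ_j$. By (3), adjunction and Lemma 3,
$$|a_j|^2=|\langle{}^*R_{L_j}^H\chi_t,k_j\rangle|^2\ll|Z_j^F|^{-1}.$$
Put
$$\mu_t=\sum_j a_j\zeta_j^{-1}q^{(\dim Z_j-\dim H)/2}Q_j.$$
The first assertion follows from (4). By orthonormality,
$$\sum_y|\mu_t(y)|^2=|H^F|\sum_j|a_j|^2q^{\dim Z_j-\dim H}.$$
Each $j$ contributes a bounded amount by (1), and there are boundedly many $j$ by (C). ∎

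By (C), the number of nilpotent $y\in\mathfrak h^F$ with $\dim y^H\le d$ is $\ll q^d$. So Cauchy–Schwarz gives, for every $d$,
$$\sum_{\dim y^H\le d}|\mu_t(y)|\ll q^{d/2}.\tag{6}$$

## 4. Whittaker spaces

Let $y\in\mathfrak h^F$ be nilpotent, and let $\lambda$ be a cocharacter of $H$ adapted to $y$. Put $\mathfrak h_i=\mathfrak h\cap\mathfrak g_i$ and $U_H=U_1\cap H$. Then $\dim U_H=\dim\mathfrak h_{\ge1}$.

**Lemma 5.**

(a) *$\dim y^H=2\dim U_H-\dim\mathfrak h_1$.*

(b) *Every nilpotent $x\in y+\mathfrak h_{\ge-1}^F$ satisfies $\dim x^H\ge\dim y^H$. Those for which equality holds form the $U_H^F$-orbit of $y$, which has $q^{\dim U_H}$ elements.*

*Proof.* (a) The map $\operatorname{ad}y:\mathfrak h_i\to\mathfrak h_{i-2}$ is injective for $i\ge1$. By duality it is surjective for $i\le1$. Hence $\dim[\mathfrak h,y]=\dim\mathfrak h_{\ge1}+\dim\mathfrak h_{\le-2}$, which gives (a).

(b) The action $\tau*x=\tau^2\operatorname{Ad}(\lambda(\tau))x$ of $\mathbb G_m$ preserves every nilpotent orbit and contracts $y+\mathfrak h_{\ge-1}$ to $y$. So $y$ lies in the closure of $x^H$. This proves the inequality, with equality exactly when $x$ lies in
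$$X=y^H\cap(y+\mathfrak h_{\ge-1}).$$

The tangent space of $X$ at $y$ lies in $[\mathfrak h,y]\cap\mathfrak h_{\ge-1}=[\mathfrak h_{\ge1},y]$, which has dimension $\dim U_H$. The orbit $Y=y^{U_H}\subseteq X$ is closed, because $U_H$ is unipotent. It has dimension $\dim U_H$, because the stabiliser is trivial. Thus $X$ is smooth at $y$ and coincides with $Y$ near $y$.

Both $X$ and $Y$ are stable under the contracting action, so $X=Y$. Since $U_H$ acts freely on $Y$, the set $Y^F$ is a single free $U_H^F$-orbit. ∎

By (B), the formula $\psi_y(u)=\psi\big((y,\log u)\big)$ defines a linear character of $U_2^F$. It is invariant under $U_1^F$ and under $t$. Let $V$ be a $G^F$-module affording $\chi$, and define
$$V_y=\{v\in V: uv=\psi_y(u)v\text{ for all }u\in U_2^F\}.$$
This space is stable under $U_1^F$ and $t$. It depends on $y$ and $\lambda$, but not on $t$.

**Lemma 6** (Kawanaka). *$\dim V_y$ is an integer multiple of $q^{\dim\mathfrak g_1/2}$.*

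*Proof.* By (B), $U_1^F/U_2^F\cong\mathfrak g_1^F$, and the commutator pairing defined by $\psi_y$ on this quotient is
$$(a,b)\longmapsto\psi\big(c\,([y,a],b)\big).$$
It is nondegenerate because $\operatorname{ad}y$ is injective on $\mathfrak g_1$. So, as for a Heisenberg group, every irreducible representation of $U_1^F$ lying over $\psi_y$ has degree $|\mathfrak g_1^F|^{1/2}$. ∎

**Lemma 7.** *We have*
$$\operatorname{tr}(t\mid V_y)=\sum_{x\in y+\mathfrak h_{\ge-1}^F}\mu_t(x).$$

*Proof.* Put $P=U_2^F$ and $P_0=C_P(t)$. The trace is the mean over the coset $tP$ of the function
$$tu\longmapsto\chi(tu)\overline{\psi_y(u)}.$$
This function is invariant under conjugation by $P$, because $t$ fixes $\psi_y$.

Consider the map $P\times P_0\to tP$ given by $(a,v)\mapsto a(tv)a^{-1}$. By uniqueness of Jordan decomposition, the image determines $ata^{-1}$, and hence the coset $aP_0$. So each fibre has at most $|P_0|$ elements. By counting, each has exactly $|P_0|$. The mean over $tP$ therefore equals the mean over $tP_0$.

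Since $\log P_0=\mathfrak h_{\ge2}^F$, Proposition 4 gives
$$\operatorname{tr}(t\mid V_y)=\sum_{x\in\mathfrak h^F}\mu_t(x)\cdot\frac1{|\mathfrak h_{\ge2}^F|}\sum_{a\in\mathfrak h_{\ge2}^F}\psi\big((x-y,a)\big).$$
The orthogonal complement of $\mathfrak h_{\ge2}$ in $\mathfrak h$ is $\mathfrak h_{\ge-1}$, and the lemma follows. ∎

If $\mu_t\ne0$, put
$$d_t=\max\{\dim y^{H_t}:\mu_t(y)\ne0\}.$$
Lemmas 5(b) and 7 together give
$$\operatorname{tr}(t\mid V_y)=q^{\dim U_H}\mu_t(y)\qquad\text{whenever }\dim y^H=d_t.\tag{7}$$

## 5. Proof of the bound

### Proof of Theorem 1

Let $g=su$ be the Jordan decomposition. If $\mu_s=0$, then $\chi(g)=0$, so assume $\mu_s\ne0$. Also $\mu_1\ne0$, since $\chi(1)\ne0$.

**Step 1: $\chi(1)\gg q^{d_1/2}$.** Let $y\in\mathfrak g^F$ be nilpotent with $\dim y^G=d_1$, and choose a cocharacter adapted to $y$. By (7) with $t=1$, and Lemmas 5(a) and 6,
$$\mu_1(y)=q^{-\dim U_1}\dim V_y\in q^{-d_1/2}\,\mathbb Z_{\ge0}.$$
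This value is nonzero on at least one $G^F$-orbit, which has size $\gg q^{d_1}$. So in the sum
$$\chi(1)=\widehat{\mu_1}(0)=\sum_y\mu_1(y),$$
the terms with $\dim y^G=d_1$ contribute $\gg q^{d_1/2}$. By (6), the other terms have total absolute value $\ll q^{(d_1-1)/2}$. As $q$ is large, Step 1 follows.

**Step 2: $d_s\le\alpha(H_s)\,d_1$.** Choose $y$ with $\mu_s(y)\ne0$ and $\dim y^{H_s}=d_s$. Choose a cocharacter of $H_s$ adapted to $y$. By (7), $\operatorname{tr}(s\mid V_y)\ne0$. Hence $V_y\ne0$.

Now apply Lemma 7 with $t=1$ and the same cocharacter. It shows that $\mu_1(x)\ne0$ for some $x\in y+\mathfrak g_{\ge-1}^F$. By Lemma 5(b) for $G$,
$$\dim y^G\le\dim x^G\le d_1.$$
Since $y$ is the logarithm of a unipotent element of $H_s^F$, the definition of $\alpha$ gives
$$d_s=\dim y^{H_s}\le\alpha(H_s)\dim y^G\le\alpha(H_s)\,d_1.$$

**Step 3.** Combining Proposition 4, (6) and the two steps above,
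$$|\chi(su)|\le\sum_y|\mu_s(y)|\ll q^{d_s/2}\le\big(q^{d_1/2}\big)^{\alpha(H_s)}\ll\chi(1)^{\alpha(H_s)}.$$
The last implied constant is bounded because $0\le\alpha(H_s)\le1$. ∎

### Proof of Corollary 2

Write $g=su$. Since $\alpha$ is monotone, it suffices to show that $H_s\le M$. This is well known; we include the argument.

The group $L=H_s\cap M=C_{H_s}(Z^\circ(M))$ is a Levi subgroup of $H_s$ containing $u$. Suppose it is proper. Let $R\ne1$ be the unipotent radical of a parabolic subgroup of $H_s$ with Levi factor $L$.

Then $u$ lies in a connected unipotent group containing $R$ as a normal subgroup. The centre of that group meets $R$ in positive dimension. So $C_G^\circ(g)\cap R\ne1$. This contradicts $C_G^\circ(g)\le M$, since $M\cap R=L\cap R=1$. ∎

**Remark.** If $G$ is simple and $s$ is not central, then $\alpha(H_s)<1$. Otherwise $v^{H_s}$ would be dense in $v^G$ for some unipotent $v\ne1$, and $H_s$ would contain $\langle v^G\rangle=G$. So Theorem 1 gives a power saving at every element with non-central semisimple part. For isolated $s$, the bound through Levi subgroups gives only the exponent $1$.
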